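# Algebraicity of the non-abelian Hodge locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the local systems of given rank underlying integral polarized variations of Hodge structure on the fibres of a smooth algebraic family form a bounded family. This answers a question of Deligne and proves Simpson's conjecture that the non-abelian Hodge locus is algebraic.

## 1. Results

A *variation* is a polarized complex variation of Hodge structure. A local system is *Hodge* if it underlies a variation, and *integral* if it has a lattice.

Deligne [D87] proved that a smooth quasi-projective variety carries only finitely many integral Hodge local systems of rank $r$. He asked whether this holds uniformly in families [D87, Question 3.13].

For a smooth projective family $\mathcal Y\to S$, Simpson considered the locus $NL$ of integral Hodge local systems of rank $r$ on the fibres. He proved that it is proper over $S$ and closed analytic in the relative moduli spaces $M_{dR}$ and $M_{Dol}$. Hence it is algebraic if $S$ is projective. He conjectured that it is always algebraic [Si, 12.1–12.3]. This is the non-abelian analogue of the theorem of Cattani, Deligne and Kaplan [CDK].

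The best previous result is that of Engel and Tayou [ET]. They settled both problems for local systems with $\mathbb Q$-anisotropic monodromy group, a condition that excludes any nontrivial unipotent monodromy element. Components dominating $S$ are treated by Esnault and Kerz [EK], following Jost–Zuo and Katzarkov–Pantev. Hu and Zuo [HZ] treat $SL_2(\mathbb R)$-local systems on curves. We make no assumption on monodromy, rank or base.

**Theorem 1.** *Let $\mathcal Y\to S$ be a smooth morphism of complex quasi-projective varieties with connected fibres, and let $r\ge1$. There are a finite disjoint union $T$ of smooth varieties, a morphism $T\to S$, and an integral variation $\mathbb V$ on $\mathcal Y\times_ST$ with the following property. Every integral Hodge local system of rank $r$ on a fibre $Y_s$ is isomorphic to $\mathbb V_t$ for some $t$ above $s$.*

**Corollary 2 (Deligne's question).** *If $S$ is connected and the family is topologically locally trivial, only finitely many representations $\pi_1(Y_0)\to GL_r(\mathbb Z)$, up to conjugacy and the action of $\pi_1(S,0)$, become Hodge on some fibre.*

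**Corollary 3 (Simpson's conjecture).** *If the family is projective, $NL$ is an algebraic variety and its inclusions in $M_{dR}$ and $M_{Dol}$ are algebraic.*

**Method.** Kato, Nakayama and Usui [KNU2] record a degenerating mixed variation by its nilpotent orbits, or log mixed Hodge structures. They control these by the mixed $SL_2$-orbit theorem and deduce that zero loci extend analytically across the boundary.

We apply this idea to characters. We reduce to punctured spheres and cut a degenerating sphere along its longest necks. Paths in the pieces span a nilpotent orbit of mixed Hodge structures. The character of an integral variation is a linear form on this space, and we show that it is exponentially close to a Hodge class of bounded norm. Hence it takes only finitely many values.

The use of traces is from [D87], approximate Hodge classes are from [CDK], and subharmonic functions on collars appear in [ET]. Section 4 adapts Hain's relative completion [H] and Beilinson's homological description of paths.

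## 2. Conventions and quoted results

### Sequences

We argue with sequences and suppress their index. Fix a non-principal ultrafilter. A statement holds if it holds on a set in the ultrafilter. Thus bounded sequences converge, and bounded integer sequences are constant. Ranks, Hodge numbers and numbers of punctures are constant.

The letters $c,C$ denote positive constants. We write $P\lesssim Q$ for $P\le CQ$, and $P\ll Q$ for $P/Q\to0$. An isomorphism is *uniform* if it and its inverse are bounded. A nilpotent operator is *nondegenerate* if it is uniformly conjugate to a constant one. Equivalently, the nonzero singular values of its powers are $\asymp1$.

Given a scale $L\to\infty$, a quantity is *moderate* if it is at most $e^{o(L)}$, and *negligible* if it is at most $e^{-cL}$. The moderate sequences form a valuation ring $\mathcal O$ in an algebraically closed field, and the negligible ones form its maximal ideal. By Hensel's lemma, every subfield of $\mathcal O$ lies in one that maps isomorphically onto the residue field. A sequence of points of an irreducible variety $B$ is *generic* if evaluation embeds $\mathbb C(B)$ in $\mathcal O$.

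### Hodge theory

A *mixed variation* is an admissible graded-polarizable variation of rational mixed Hodge structure with a lattice. We use nilpotent orbits, nearby cycles and direct images as in [Sch, K, Sa], and the following results.

**(R1)** For a flat bundle with a metric, write $\nabla=D+\Psi$ with $D$ unitary and $\Psi$ self-adjoint. For a variation on a hyperbolic Riemann surface, $D*\Psi=0$, and $|\Psi|\le C$ in the hyperbolic metric (the Schwarz lemma). On a smooth quasi-projective variety, a Hodge local system is a direct sum of simple Hodge ones. The variation on a simple one is unique up to shifting indices and scaling the polarization [D87].

In (R2)–(R4) the base is $(\Delta^*)^d$, with coordinates $s_j=e^{2\pi i\zeta_j}$ and unipotent monodromies $e^{N_j}$. We take $\zeta=\xi+i\eta$ with $\xi$ bounded and all $\eta_j\to\infty$, and put $N(\zeta)=\sum\zeta_jN_j$.

**(R2)** [CKS] The Hodge norm of a pure variation differs from a constant norm by at most a power of $\max\eta_j$. Suppose $\eta_1\asymp\dots\asymp\eta_e\asymp\max\eta_j$. Then the induced norm on $\mathrm{Gr}_l^{W(N_1+\dots+N_e)}$ is comparable to $\eta_1^{l/2}$ times the Hodge norm of the limit variation in the other variables.

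**(R3)** [CDK, Theorem 2.16] In a pure rational variation of weight $0$, take integral vectors of bounded Hodge norm whose angle with $F^0(\zeta)$ is at most $e^{-c\max\eta_j}$. Then the sequence is constant and lies in $W(\sum N_j)_0$.

**(R4)** [KNU1], [BP, §2] Let a mixed variation have weight filtration $M$ and limit $(F_\infty,M^\infty)$. Its local normal form is
$$F(\zeta)=e^{N(\zeta)}e^{\Gamma(s)}F_\infty,\qquad \Gamma(0)=0,\qquad [N_j,\Gamma|_{s_j=0}]=0.$$
The canonical real grading $\hat Y$ of $M$ attached to $(F(\zeta),M)$ converges to a grading that preserves $M^\infty$. The grading $\hat Y$ is functorial, and is given by universal polynomials in Deligne's bigrading and its conjugate.

**(R5)** (Deligne; see [Sw].) Let $H=\bigoplus H_m$ have a finite graded filtration $W$ and a nilpotent operator $N$ of degree $-2$ preserving $W$. Suppose all maps $N^j:\mathrm{Gr}^W_wH_{w+j}\to\mathrm{Gr}^W_wH_{w-j}$ are bijective. Then $W$ has a functorial graded splitting, unchanged by scaling $N$. This includes infinite-dimensional $H$, which are directed unions of finite-dimensional ones.

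**(R6)** [EK, Theorem 1.1 and Remark 1.2] Consider a smooth family over a smooth base, with a relative normal crossings compactification. Suppose it has a section, or its fibres are hyperbolic curves. An integral variation on one fibre whose local system has finite orbit under the fundamental group of the base extends to an integral variation on the total space, after finite étale base change. Also, an integral local system is Hodge if its restriction to a general complete intersection curve is Hodge.

We need one form of the openness property in [KU].

**Lemma 2.1.** *Let $e^{zN}F$ be a nilpotent orbit polarized by a hermitian form $Q$ for $\operatorname{Im}z\ge1$. Let $(F',Q')\to(F,Q)$, where $NF'^p\subset F'^{p-1}$ and $N$ is skew for $Q'$. Then $(e^{zN}F',Q')\to(e^{zN}F,Q)$ in the Hodge metric, uniformly on $\operatorname{Im}z\ge1$.*

*Proof.* The scheme of flags with $NF'^p\subset F'^{p-1}$ has tangent space $\ker(\operatorname{ad}N:\mathfrak{gl}/F^0\to\mathfrak{gl}/F^{-1})$ at $F$. By strictness, this is the tangent space to the orbit of the centralizer of $N$. Hence $F'=gF$ and $Q'=Q(g'\cdot,\cdot)$, with $g,g'\to1$ commuting with $N$. Endomorphisms commuting with $N$ have bounded Hodge norm. ∎

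## 3. Approximate Hodge classes

Keep the setting of (R4), with a scale $L\gtrsim\max\eta_j$. An *approximate Hodge class* is a moderate sequence of rational vectors, with bounded denominators, at negligible distance from $F^0(\zeta)$. The class in $\mathrm{Gr}^M_m$ of one lying in $M_m$ is again one, because $\mathrm{Gr}_F\mathrm{Gr}^M$ is locally free on the canonical extension.

**Lemma 3.1.** *If $v\ne0$ is an approximate Hodge class in a pure variation of weight $m$, then $m\ge0$ and $\|v\|^2\gtrsim\max(1,\eta_1,\dots,\eta_d)^{-m}$.*

*Proof.* If $m<0$, then $F^0\perp\bar F^0$, so $v$ is negligible and hence zero.

For the bound, induct on $d$; the case $d=0$ is clear. Assume that $\eta_1$ is largest and $\|v\|\le1$. By (R2), $v$ is an approximate Hodge class at scale $\eta_1$. Let $\bar v\neq0$ be its top class for $W(N_1)$, of weight $m'$. By the nilpotent orbit theorem, $\bar v$ is an approximate Hodge class in the remaining variables. So $m'\geq0$ and $\|\bar v\|^2\gtrsim\eta_1^{-m'}$. By (R2), $\|v\|^2\gtrsim\eta_1^{m'-m}\|\bar v\|^2$. ∎

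**Lemma 3.2.** *Let $v\in M_0$ be an approximate Hodge class whose image $\bar v\in\mathrm{Gr}^M_0$ has bounded Hodge norm. Then $v$ is constant and $N(\eta)v$ is bounded.*

*Proof.* By (R3), $\bar v$ is constant and lies in $M^\infty_0\mathrm{Gr}^M_0$. The Hodge projectors on $\mathrm{Gr}^M$ are moderate. Reducing modulo negligible quantities therefore gives a mixed Hodge structure over a real closed field, in which $v$ is a Hodge class. Thus $\hat Yv$ is negligible. By (R4), $v$ converges, so it is constant, and it lies in $M_0^\infty$.

For the second assertion we use derivatives, as in [Sn]. Put $p(t)=e^{-tN(\eta)}e^{-N(\xi)}v$. Then $e^{-\Gamma}p(i)$ is negligibly close to $F^0_\infty$. By (R4), $(\operatorname{ad}N(\eta))^j\Gamma\to0$ for all $j\geq0$.

Suppose $p$ is unbounded. Then $p/|p|$ tends to a nonzero real polynomial $P$ with
$$P(0)=0,\qquad P^{(j)}(i)\in F_\infty^{-j},\qquad P^{(j)}(t)\in M^\infty_{-2j}.$$
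Project $P$ to its top weight $-m$. We have $m\ge2$, and the projection has degree at most $m/2$. Its component of type $(-a,-b)$ vanishes to order at least $a$ at $i$ and at least $b$ at $-i$. Since $a+b=m$, every component is zero, a contradiction. ∎

## 4. Path algebras

A *Hodge family* is a smooth connected quasi-projective variety $B$, a morphism $B\to M_{0,n}$, and an integral variation $\mathbb V$ on the resulting family $\mathcal U\to B$ of punctured spheres. The letter $\sigma$ denotes simple factors of $\mathbb V_b$.

For $x,x'\in U_b$, take the rational span of the homotopy classes of paths from $x$ to $x'$. Let $J$ be the ideal acting as zero on $\mathbb V_b$, and let $\mathcal A_k(x,x')$ be the quotient by $J^k$. Put $\mathcal S=\mathcal A_1$. Then
$$\mathcal S(x,x')_{\mathbb C}=\bigoplus_\sigma\operatorname{Hom}(\sigma_x,\sigma_{x'}).$$
This is the commutant of $\operatorname{End}(\mathbb V_b)$, so it is a subvariation of $\operatorname{Hom}(\mathbb V_x,\mathbb V_{x'})$. By uniqueness in (R1), it is a rational variation of weight $0$. The trace and reversal of paths polarize it.

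**Lemma 4.1.** *The $\mathcal A_k$ are mixed variations $(W,F)$ on $\mathcal U\times_B\mathcal U$, with $W_0=\mathcal A_k$ and $W_{-1}=J$. Projections, units and composition are morphisms. As mixed variations,*
$$(J/J^2)(x,x')=H_1\big(U_b,\ \mathcal S(\cdot,x')\otimes\mathcal S(x,\cdot)\big).$$

*Proof.* Given $\mathcal A_k$, put $\mathcal L=\mathcal S(\cdot,x')\otimes\mathcal A_k(x,\cdot)$. Computing Tor over the group algebra gives $H_0(U_b,\mathcal L)=\mathcal S$ and $H_1(U_b,\mathcal L)=J^k/J^{k+1}$. Take the cone of
$$\mathcal S(x,x')\oplus\mathcal A_k(x,x')\to C_*(U_b,\mathcal L),\qquad(s,f)\mapsto(s\otimes1)[x]-(1\otimes f)[x'].$$
Its $H_1$ is an extension of $\mathcal A_k$ by $J^k/J^{k+1}$. A path $\gamma$ with coefficient $\gamma_{[t,1]}\otimes\gamma_{[0,t]}$ defines a cycle in the cone. On $J^k$ this induces the Tor isomorphism, so it identifies $H_1$ of the cone with $\mathcal A_{k+1}$. Forming the cone in mixed Hodge modules gives the mixed variation.

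On the diagonal, $(1,1)$ maps to zero, so the unit lifts to a flat Hodge section $1'$. Flatness makes $1'$ central. Transport the structure by multiplication by its inverse. This makes the unit Hodge and does not change $\mathcal A_k$ or $J^k/J^{k+1}$. The latter has negative weights.

Finally, let $E$ be a mixed variation on $U_b$ killed by $J^k$. Evaluation $\operatorname{Hom}(\mathcal A_k(x,\cdot),E)\to E_x$ is a bijective morphism, hence an isomorphism. So composition is a morphism. ∎

Canonical extensions are taken equivariantly on a finite Galois cover on which local monodromy is unipotent. Degrees are divided by the degree of that cover.

**Lemma 4.2.** *Let $E$ be a flat bundle on $U_b$ with a flat flag of length at most $k$ whose quotients are among the $\sigma$. Let $F$ be a Griffiths transverse filtration by subbundles of the canonical extension. Suppose it induces, without saturation, a Hodge filtration on each quotient. Then $F^p\mathcal A_k(x,x')$ maps $F^qE_x$ into $F^{p+q}E_{x'}$.*

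*Proof.* Let $H^j(E)$ be the direct limit over $k$ of the hypercohomology of $F^q$ of the logarithmic de Rham complex of $\mathcal Hom(\mathcal A_k(x,\cdot),E)$.

An extension of $\mathcal A_k(x,\cdot)$ by $\sigma$ splits after pullback to $\mathcal A_{k+1}(x,\cdot)$. By degeneration of the Hodge spectral sequence, $H^1(\sigma)=0$. Evaluation at $1$ gives $H^0(\sigma)=F^q\sigma_x$. Induction on the flag now gives $H^1(E)=0$ and $H^0(E)=F^qE_x$, which is the assertion. ∎

Fix a large $k$ and write $\mathcal A=\mathcal A_k$. At a puncture $a$ use the coordinate $u_a=e^{2\pi iz_a}$, equal to $t-a$ or $1/t$. Let $T_a$ be the semisimple part of local monodromy, with $T_a^\nu=1$. Let $N_a$ be the logarithm of the unipotent part, with sign chosen so that $e^{-z_aN_a}F(z_a)$ has period $\nu$.

Nearby cycles as $(x,x')\to(a,a')$ give mixed variations $\mathcal A(a,a')$ on $B$. Their weight filtration $M$ is the monodromy filtration, relative to $W$, of
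$$\mathsf Nf=N_{a'}f-fN_a.$$
Composition is a morphism. The elements $T_a,N_a\in\mathcal A(a,a)$ have types $(0,0)$ and $(-1,-1)$. The associated nilpotent orbit is
$$F^p(z_a,z_{a'})=e^{z_{a'}N_{a'}}\,F^p\mathcal A(a,a')\,e^{-z_aN_a}.$$
By (R5), $\mathrm{Gr}^M\mathcal A=\bigoplus G_w$ with $G_w\cong\mathrm{Gr}^M\mathrm{Gr}^W_w\mathcal A$. By functoriality this is a decomposition of variations.

**Lemma 4.3.** *The algebra $\bigoplus_{a,a'}\mathrm{Gr}^M\mathcal A(a,a')$ is generated by $G_0$, $G_{-1}$, the $T_a$ and the $N_a$.*

*Proof.* Deligne's bigrading identifies $\mathrm{Gr}^M\mathcal A_{\mathbb C}$ with $\mathcal A_{\mathbb C}$, respecting composition, $W$, $T_a$ and $N_a$. The generated subalgebra $\mathcal C$ maps onto $\mathcal A/W_{-2}$.

If $\mathcal C$ is proper, then $\mathcal C\cap J$ does not map onto $J/J^2$. Some nonsplit extension of simple $\mathcal A$-modules then splits over $\mathcal C$. It splits near every puncture, so its class lies in $W_1H^1$. By Lemma 4.1 it is killed by $W_{-2}$. But then it splits over $\mathcal A$. ∎

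## 5. Estimates on punctured spheres

Let $Z\subset\mathbb P^1$ be a sequence of ordered sets of $n$ points beginning with $0,1,\infty$, and let $U=\mathbb P^1\setminus Z$. With $d\le1$ the chordal distance, put
$$y(t)=-\log d(t,Z),\qquad U(R)=\{y<R\},\qquad \ell=1+\max_{a\ne a'}\big(-\log d(a,a')\big).$$
We call $y$ the *depth*. Pointwise norms refer to the spherical metric divided by $d(t,Z)$.

The sequence $Z$ converges in $\overline M_{0,n}$. Each node $e$ of the limit has a smoothing parameter $q_e\to0$, which we take to be a cross-ratio. The surface $U$ consists of boundedly many pieces of bounded geometry and diameter, cylinders of length $-\log|q_e|+O(1)$, and an infinite cylinder at each puncture. The *leg* at a puncture is the part of its cylinder with $y\ge C\ell$.

Choosing bounded arguments for the $q_e$ identifies the fundamental groups. A constant homotopy class is then represented by boundedly many radial segments and arcs of bounded length. For $R\gg\ell$, local systems on $U(R)$ and on $U$ are the same.

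By (R1), a variation on $U(R)$ has $|\Psi|\lesssim1$ on $U(R/2)$, and $|\Psi|\lesssim1/s$ at distance $s$ from the ends of a cylinder. So on $U(R/2)$ we have $\int|\Psi|^2\lesssim1$, and transport along constant homotopy classes is $O(R^C)$.

Call a flat bundle with metric $(E,\nabla,h)$ *almost harmonic at scale $R$* if $\nabla=\nabla^0+\gamma$, where $h$ is the Hodge metric of a variation with connection $\nabla^0$, and
$$\sup|\gamma|\lesssim1,\qquad\int|\gamma|^2\lesssim1/R.$$
This property is preserved by sums, duals and tensor products. Subquotients always carry the induced metric.

**Lemma 5.1.** *Let $E$ be almost harmonic at scale $R\to\infty$ on a cylinder of length $\asymp R$, with monodromy $T$. Consider the points at distance at least $cR$ from the ends.*

1. *Transport between them, with bounded winding, is uniform.*
2. *If $E$ is integral, $T^\nu$ is unipotent for a constant $\nu$.*
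3. *If $T^\nu$ is unipotent, then $\|N\|\lesssim1/R$. If also $\gamma=0$, then $e^{-zN}F(z)$ is independent of $z$ up to $O(e^{-cR})$.*

*Proof.* The area integral of $|\Psi|+|\gamma|$ on this region is bounded. Choosing a good radial segment gives (1). Choosing a good circle gives $\|T^{\pm1}\|\le1+C/R$ there.

An integral characteristic polynomial is therefore constant with roots of modulus one, and Kronecker's theorem gives (2). Also, the polynomial $j\mapsto T^{\nu j}$ is bounded for $0\le j\le R$, so $\|N\|\lesssim1/R$.

If $\gamma=0$ and $\delta>0$ is small, then $e^{-(z-z_0)N}F(z)$ stays in a bounded chart of the flag manifold for $|\operatorname{Im}(z-z_0)|\le\delta R$. It is holomorphic and periodic, so its derivative at $z_0$ is exponentially small. ∎

**Lemma 5.2.** *Let $E$ be almost harmonic at scale $R\gg\ell$ on $U(R)$. On $U(R/2)$:*

1. *The second fundamental form $\beta$ of a flat subbundle satisfies $\int|\beta|^2\lesssim1/R$. If $\gamma=0$, then $\sup|\beta|\to0$.*
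2. *The norms at any two points of a flat section of a subquotient are comparable.*

*Proof.* Let $\pi$ be the orthogonal projector onto a flat subbundle. Put $\psi=(1-\pi)\Psi\pi$ and $\mu=\operatorname{tr}(\pi\Psi)$. Flatness of the subbundle and $D*\Psi=0$ give
$$-d*\mu=2\operatorname{Re}\langle\psi+(1-\pi)\gamma\pi,\ \psi\rangle\,dA.$$
The boundary flux of $\mu$ is $O(1/R)$. By Stokes and Cauchy–Schwarz, $\int|\psi|^2$ and $\int|d*\mu|$ are $O(1/R)$. Since $\beta=2\psi^*+O(|\gamma|)$, this proves the integral bound. The pointwise statement follows because Hodge metrics are $C^\infty$-bounded on small discs in normalized flat frames.

Every circle separates, so the flux of $\mu$ through every cross-section of a cylinder is $O(1/R)$. If $v$ spans a flat quotient $E_1/E_0$, then $d\log\|v\|=\mu_0-\mu_1+O(|\gamma|)$. This form is pointwise bounded. The circular mean of $\log\|v\|$ changes by $O(1)$ along each cylinder, since lengths are $O(R)$. This proves (2). ∎

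## 6. The inductive statement

Sections 7–9 prove the following by induction on $n\geq3$.

**Theorem $H(n)$.** *Let $V$ be an integral variation on $U(L)$, where $L\gg\ell$. There are a fixed Hodge family $(B,\mathbb V)$ and a generic sequence $b\in B$ whose punctures are negligibly close to $Z$, such that the following hold on $U_b(cL)$ for small $c>0$.*

**(a)** *The semisimplification of $V$ is $\mathbb V_b$.*

**(b)** *Take points $x_a$ of depth $cL$ on the legs, with coordinates $z_a$. Up to negligible error, moderate elements of $F^p(z_a,z_{a'})$ act by elements of $F^p\operatorname{Hom}(V_{x_a},V_{x_{a'}})$.*

**(c)** *Let $E$ be almost harmonic at scale $L$ on $U_b(cL)$, with simple factors among those of $V$. On $U_b(cL/2)$, every semisimple subquotient of $E$ has a uniform flat isomorphism to a sum of factors $\sigma$ with their Hodge metrics.*

The main estimate is a consequence of this statement.

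**Proposition 6.1.** *Assume the conclusion of $H(n)$. Let $E$ be as in (c), and let $\rho$ be the action of $\mathcal A$ between its fibres at depth $cL/4$. Every $\bar f\in\mathrm{Gr}^M_m\mathcal A(a,a')_{\mathbb C}$ has a lift $f\in M_m$ with*
$$\|\rho(f)\|\lesssim L^{m/2}\|\bar f\|,$$
*where the norm on the right is the Hodge norm at $b$.*

*Proof.* Let $A(a,a')$ consist of the sequences $f\in\mathcal A(a,a')_{\mathbb C}$ with $\rho(f)$ bounded. These form an algebra $A$ containing $T_a$ and $LN_a$.

Since $b$ is generic, its local coordinates on a normal crossings compactification of $B$ have logarithms $o(L)$. Thus (R2) applies with the leg variables dominant. It shows that the hard Lefschetz isomorphisms of $LN_a$ are uniform. So $LN_a$ is nondegenerate on each $\sigma$ at depth $\asymp L$.

*Step 1. For $w=0,-1$, the space $\mathrm{Gr}^W_wA$ contains all elements whose Hodge norm at the chosen points is $O(L^{-w/2})$.*

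By Hahn–Banach, it suffices to take a linear form $\phi$ with $|\phi(f)|\le\|\rho(f)\|$ that kills $W_{w-1}$, and show that its Hodge norm on $\mathrm{Gr}^W_w$ is $O(L^{w/2})$. Write $\phi(f)=\lambda(fv)$, with $v$ and $\lambda$ a bounded vector and covector of a power of $E$. Let $E'$ be the local system generated by $v$.

If $w=0$, then $\lambda$ descends to the semisimple quotient $E'/JE'$, and (c) gives the bound.

If $w=-1$, then $\lambda$ descends to $E'/J^2E'$. This is an extension of two semisimple subquotients, to which (c) applies. Let $\beta$ be its second fundamental form, and put $\mathcal L=\mathcal S(\cdot,x')\otimes\mathcal S(x,\cdot)$. Up to sign, $\phi|_{J/J^2}\in H^1(U_b,\mathcal L^\vee)$ is represented on $U_b(cL/2)$ by
$$\omega(s'\otimes s)=\lambda(s'\beta s v),\qquad\int|\omega|^2\lesssim1/L.$$
Since $\phi$ kills $W_{-2}$, this class lies in $W_1H^1=H^1(\mathbb P^1,j_*\mathcal L^\vee)$. So $\omega=\nabla u$ on each leg.

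On the cylinder $cL/4<y<cL/2$ there is a uniform frame with $\nabla=d\pm(N+i\alpha)\,d\operatorname{Re}z$, where $\alpha$ is constant, real, diagonal and commutes with $N$. As $LN$ is nondegenerate, Fourier expansion gives $\int|u|^2\lesssim L^2\int|\nabla u|^2$ there, after subtracting a flat section from $u$.

Cutting off $u$ now gives a compactly supported representative of $L^2$-norm $O(L^{-1/2})$. By [Z], this bounds the Hodge norm of the class.

*Step 2. Every element of $\mathrm{Gr}^W_wA\cap M_m\mathrm{Gr}^W_w\mathcal A$ lifts to $W_wA\cap M_m$.*

Regard $A\subset\mathcal A$ as vector spaces of sequences, and put $\mathsf n=L\mathsf N$. By nondegeneracy, $LN_a$ belongs to a bounded $\mathfrak{sl}_2$-triple in $\mathcal S(a,a)$. This triple lies in $\mathrm{Gr}^W_0A$ by Step 1. So $\mathsf n$ is part of an $\mathfrak{sl}_2$-action on $\mathrm{Gr}^W\mathcal A$ preserving $\mathrm{Gr}^WA$.

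Induct on $w$. It suffices to treat $\bar f$ with $\mathsf n^{j+1}\bar f=0$ and $m=w+j$. Choose a lift $f\in A$, and write $f\equiv g\pmod{M_m}$ with $g\in W_{w'}$ and $w'<w$. Then
$$\mathsf n^{j+1}g\equiv\mathsf n^{j+1}f\pmod{M_{m-2j-2}},\qquad \mathsf n^{j+1}f\in W_{w-1}A.$$
By induction, we can move $\mathsf n^{j+1}f$ into $W_{w'}A$ by subtracting elements of $A\cap M_{m-2j-2}$.

On $\mathrm{Gr}^W_{w'}\mathcal A/\mathrm{Gr}^W_{w'}A$, the operator $\mathsf n^{j+1}$ is injective in $\mathfrak{sl}_2$-weights greater than $m-w'$. Hence $g\in M_m+W_{w'}A+W_{w'-1}$. Changing $f$ therefore lowers $w'$. Repeating this gives the lift.

*Step 3.* By Step 2, $\mathrm{Gr}^MA$ satisfies the hypothesis of (R5). By functoriality it is the sum of its intersections with the $G_w$. By Steps 1 and 2 and (R2), it contains all elements of $G_0$ and $G_{-1}$ of weight $m$ and norm $O(L^{-m/2})$. The same holds for the lines spanned by $T_a$ and $N_a$.

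By Lemma 4.3, a finite sum of tensor products of these variations maps onto $\mathrm{Gr}^M_m\mathcal A$. This morphism of polarizable variations has a section, and the section has bounded Hodge norm. So all elements of $\mathrm{Gr}^M_m\mathcal A$ of norm $O(L^{-m/2})$ lie in $\mathrm{Gr}^M_mA$. ∎

## 7. The character is constant

From now on, assume $H(n')$ for $n'<n$, and let $V$ be as in $H(n)$. Its simple factors $\sigma$ are not yet known to be Hodge. Give them metrics $h$ as subquotients of $V$.

**Proposition 7.1.**

1. *The character $\chi$ of $V$ is constant.*
2. *There is a polydisc $X\to\overline M_{0,n}$, étale over $M_{0,n}$, in which the preimage $X^\circ$ of $M_{0,n}$ is the complement of some coordinate hyperplanes. The sequence $Z$ lifts to a sequence in $X^\circ$ tending to $0$. Each $\sigma$ comes from a fixed local system on the total space over $X^\circ$.*
3. *Let $x_a$ be a point of depth $\asymp\ell$ on a leg, and give $\mathcal S=\bigoplus\operatorname{End}\sigma_{x_a}$ the operator norm. Let $E$ be almost harmonic at scale $R\gg\ell$ on $U(R)$, with factors among the $\sigma$. Every bounded element of $\mathcal S$ lifts to an element of the group algebra acting boundedly on $E_{x_a}$. Moreover, $\ell N_a$ is nondegenerate on each $\sigma_{x_a}$.*

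*Proof.* A character of given rank is determined by its values on finitely many loops. If $\ell$ is bounded, constant loops act boundedly. Their traces are integers, hence constant, and all three assertions follow.

Suppose $\ell\to\infty$, and work at scale $\ell$.

*The nilpotent orbit.* Cut the cylinders whose lengths are $\asymp\ell$. For each resulting piece $v$, choose one point of $Z$ beyond each of its ends, and normalize by a Möbius transformation. This gives a configuration $Z_v$ of fewer than $n$ points, with $\ell(Z_v)\ll\ell$ and $U_{Z_v}(c\ell)\subset U(L)$. Induction gives $B_v$, $b_v$ and $\mathcal A_v$.

Choose a base point in the middle of each cut cylinder, and use the points $x_a$ on the original legs. By Lemma 5.1, both (b) and Proposition 6.1 remain valid at these points. We use coordinates $z_a$ centred at the unperturbed points of $Z_v$.

For a composable sequence of passages through pieces, form
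$$\mathcal T=\bigotimes\mathcal A_v(a,a'),$$
with weight filtration $M$ and with Hodge filtration given by the $F(z_a,z_{a'})$. This is a mixed variation on the product $P$ of the $B_v$ and a torus with coordinates $e^{2\pi iz_a/\nu}$. It is admissible because the $N_a$ act by morphisms of type $(-1,-1)$. Its graded pieces come from $\prod B_v$.

Choose algebraic local coordinates at the limit point in a normal crossings compactification, and extract roots. We are then in the setting of §3. By genericity, $\eta_j\ll\ell$ for all coordinates of the $B_v$.

*Proof of (1).* For a closed sequence of passages, the trace of the product is a linear form $\chi\in\mathcal T^\vee$. It is moderate and takes integer values on paths. Elements of $F^1\operatorname{End}V_x$ have trace zero. So (b) shows that $\chi$ is an approximate Hodge class.

Let $\bar\chi$ be its top class, of weight $m$. Applying Proposition 6.1 to each tensor factor gives
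$$\|\bar\chi\|^2\lesssim\ell^{-m}.$$
If $m>0$, Lemma 3.1 on $\prod B_v$ gives $\|\bar\chi\|^2\gg\ell^{-m}$, a contradiction. Hence $\chi\in M_0$, and its class in $\mathrm{Gr}^M_0$ is bounded. By Lemma 3.2, $\chi$ is constant and $N(\eta)\chi$ is bounded. Every free homotopy class of loops occurs in some $\mathcal T$, so (1) follows.

*Proof of (2).* Up to a factor tending to $1$, each $q_e$ is the value of an invertible function on $P$. For an uncut node this function is a cross-ratio on $B_v$. For a cut node it is $u_au_{a'}$ times a unit on $B_v\times B_{v'}$. Let $m_{ej}$ be its order along the $j$-th coordinate. Then
$$-\log|q_e|=2\pi\sum_jm_{ej}\eta_j+O(1),$$
and the $j$-th monodromy acts on loops by the product of Dehn twists with exponents $(m_{ej})_e$.

Apply the boundedness of $N(\eta)\chi$ to finitely many $\mathcal T$ that determine the character. It follows that $(-\log|q_e|)_e$ stays at bounded distance from a subspace $\mathfrak t$ spanned by exponent vectors of twists fixing $\chi$.

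Subdivide the positive orthant into regular cones, on each of which the rational linear forms defining $\mathfrak t$ have constant sign. In the resulting toric modification, $Z$ converges to the stratum of some cone. Those linear forms are bounded on our sequence, so this cone lies in $\mathfrak t$.

Take a polydisc at the limit point and extract roots of its boundary coordinates. Its local fundamental group then fixes each $\sigma$ up to isomorphism. Choose a section of the family and intertwiners of determinant one. They commute up to roots of unity, so they commute after extracting further roots. This extends $\sigma$.

*Proof of (3).* Now let $\mathcal T$ be a finite sum of the spaces above, for passages from $x_a$ to $x_a$, that maps onto $\mathcal S$. For $j\ge0$, the bilinear form $(f,g)\mapsto\chi(fN_a^jg)$ has rank $d=\dim N_a^j\mathcal S$. By the proof of (1), it is an approximate Hodge class in $M_0$ of $(\mathcal T\otimes\mathcal T(j))^\vee$.

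Its $d$-th exterior power is a nonzero approximate Hodge class in $M_0$. By Lemma 3.1, its class in $\mathrm{Gr}^M_0$ has norm $\gtrsim1$. Evaluate it on homogeneous unit vectors, lift these by Proposition 6.1 for $E\oplus V$, and rescale. We obtain elements $f_1,\dots,f_d,g_1,\dots,g_d$ acting boundedly on $E\oplus V$, with
$$\big|\det\big(\chi(f_p(\ell N_a)^jg_q)\big)_{p,q}\big|\gtrsim1.$$
For $j=0$, the $f_p$ therefore give a uniform basis of $\mathcal S$. For $j>0$, the nonzero singular values of $(\ell N_a)^j$ are bounded below. ∎

**Corollary 7.2.**

1. *For $E$ as in 7.1(3) with $R\le L$, each semisimple subquotient has a uniform flat isomorphism on $U(R/2)$ to a sum of the $(\sigma,h)$.*
2. *On each leg, $yN_a$ is nondegenerate on $(\sigma,h)$ at all depths $y\le L/2$.*
3. *Let $\sigma,\sigma'$ be simple subquotients of $V$. Let $u$ be a bounded section of $\mathcal Hom(\sigma,\sigma')$ on $U(cL)$, with $\sup|\nabla u|\to0$ and $\int|\nabla u|^2\lesssim1/L$. If $\ell\ll R\ll L$, then $u$ differs from a flat section by $o(1)$ uniformly on $U(R)$.*

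*Proof.* (1) By 7.1(3), the unit ball of $\mathcal S$ acts boundedly on the subquotient at $x_a$. Averaging the metric over the unitary group of $\mathcal S$ gives a uniform module isomorphism there. Apply Lemma 5.2(2) to it and to its inverse.

(2) Let $E_0$ be a sum of standard $SL_2$-orbits on the leg, twisted by unitary characters, with the same monodromy as $\sigma$. By 7.1(3), there is a flat isomorphism $\phi:\sigma\to E_0$ that is uniform at $x_a$.

Locally, $\log\|\phi\|=\log\|\det W_1\|-\log\|\det W_0\|$ for flat subbundles $W_0\subset W_1$ of $V^\vee\otimes E_0$. Here $W_0$ is a global flat subbundle of $V^\vee$ tensored with $E_0$. By the proof of Lemma 5.2, the circular mean of the second term has slope $O(1/L)$. The mean of the first term is convex, with slope $O(1/L)$ at depth $L/2$. So $\|\phi\|$ stays bounded as the depth increases. The same holds for $\phi^{-1}$, and the assertion holds for $E_0$.

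(3) Extend $u$ to $\tilde u\in\operatorname{End}V$ by orthogonal splittings. Give $V\oplus V$ the metric $\|v'+\tau\tilde uv\|^2+\|v\|^2$, where $\tau\to\infty$ slowly. By Lemma 5.2(1), it is almost harmonic at scale $2R$, with $|\gamma|=\tau|\nabla\tilde u|$.

Apply 7.1(3) and pass to the subquotient $\sigma'\oplus\sigma$. At $x_a$, the commutator $\tau(su-us)$ is bounded for bounded $s\in\mathcal S$. Averaging gives a flat $u_0$ with $\tau(u-u_0)$ bounded at $x_a$.

Thus the flat map $(v',v)\mapsto(v'+\tau u_0v,v)$, from the new metric to the old one, is bounded at $x_a$. By Lemma 5.2(2) it is bounded on $U(R)$, and hence so is $\tau(u-u_0)$. ∎

## 8. From a truncated sphere to the whole sphere

We now work at scale $L$.

**Proposition 8.1.** *After moving $Z$ negligibly, its coordinates lie in a subfield of $\mathcal O$ and each $\sigma$ is Hodge on $U$. There is also a filtered flat bundle $(V',F')$ on $U$ as in Lemma 4.2, with the same simple factors as $V$. It is negligibly close to $(V,F)$ on $U(cL)$, and to its own nilpotent orbits at depth $cL$.*

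*Proof.*

*Step 1. Moving the punctures.* Use the polydisc $X$ of 7.1(2). The germs at $0$ that are negligible on our sequence form a prime ideal. It contains no boundary coordinate, because $\ell\ll L$. By the Łojasiewicz inequality, the sequence is negligibly close to the zero set $X'$ of this ideal.

Move the sequence onto $X'$, and decrease $L$ by a constant factor so that $V$ is still defined on $U(L)$. The field $\kappa$ of meromorphic germs on $X'$ now embeds in $\mathcal O$. Choose $\kappa\subset\kappa'\subset\mathcal O$ mapping isomorphically onto the residue field.

*Step 2. An algebraic frame.* Call a function *tame* if it is bounded by $e^{o(L)+Cy}$ along constant homotopy classes of paths. Apply Deligne's regular extension [D70] on $\mathbb P^1\times X$ and relative GAGA. This makes each $\sigma$ a regular singular connection over $\kappa[U]$. That ring is principal, so the bundle is trivial. By regularity, the fundamental matrix and its inverse are tame.

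In an orthonormal basis adapted to a Jordan–Hölder flag, the monodromy of $V$ is moderate. By simplicity, a moderate conjugation makes its diagonal blocks constant. We claim that $V$ has a block triangular connection matrix $\Omega$ over $\mathcal O[U]$, with the diagonal blocks just chosen.

Solve for the other blocks in order of their distance from the diagonal. At each stage, the discrepancy in monodromy is a moderate cocycle with values in some $\mathcal Hom(\sigma,\sigma')$. It is corrected by a regular form and a change of initial value. The coefficients are moderate because the period matrix of $H^1(U,t_0;\mathcal Hom(\sigma,\sigma'))$ has moderate inverse, by the comparison theorem and regularity of the Gauss–Manin connection.

The fundamental matrix of $\Omega$ is built from iterated integrals of tame functions. So $h$ and $h^{-1}$ are tame in this frame on $U(L/2)$.

*Step 3. An algebraic filtration.* The curvature of $\det F^p$ is $O(|\Psi|^2)$. It is pointwise bounded and has bounded mass on $U(L/2)$, so it has a logarithmic potential of size $O(\ell+y)$. Correct the metric by this potential, and remove the remaining unitary monodromy by real powers of the functions $t-a$. We obtain a holomorphic generator $s_p$ of $\det F^p$ with $\log\|s_p\|=O(\ell+y)$.

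The coordinates of $s_p$ are tame. Apply Cauchy's formula on circles of depth about $L/3$. The coefficient of $u_a^{-j}$ is at most $e^{o(L)+(C-j)L/3}$. Truncating at a fixed large order gives regular functions over $\mathcal O$, with negligible error on $U(L/4)$.

Replace their coefficients, and those of $\Omega$, by their representatives in $\kappa'$. The Plücker, incidence and transversality equations hold in the residue field, so they hold over $\kappa'$. We obtain $(V',F')$ over $\kappa'$, with unchanged diagonal blocks. By tameness, its connection, transport and filtration are negligibly close to those of $V$ on $U(cL)$ for small $c$.

Let $G$ be a subbundle of $V'$ or of $\sigma$, defined over $\kappa'$. Extend it as a subbundle of the canonical extension, with limit $G_a$ at $a$. Beyond some depth $o(L)$,
$$e^{-z_aN_a}G(z_a)=G_a+O\big(e^{o(L)-y/\nu}\big).\tag{1}$$
To see this, put $u_a=w^\nu$. A gauge transformation over $\kappa'$ gives a logarithmic pole with nilpotent residue. Nonzero elements of $\kappa'$ have moderate inverses, so the Frobenius series is $1+O(e^{o(L)}|w|)$. For the same reason, a generator of $\det G$ is $v_0+O(e^{o(L)}|w|)$ with $|v_0|^{\pm1}$ moderate.

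At depth $cL$, both $N_a$ and $\Psi$ are $O(1/L)$. So (1) and Stokes' theorem give
$$\deg G=\int_{U(cL)}c_1(G,h)+O(1/L).\tag{2}$$

*Step 4. An energy identity.* Take a flat bundle with a metric $h$ and a transverse holomorphic filtration $F$. Split $F$ orthogonally, and let $Q_F$ be $(-1)^ph$ on the summand of degree $p$. Decompose the connection by degree:
$$\nabla=\theta+\nabla_0+\alpha_1+\alpha_2+\cdots.$$
Here $\theta$ has degree $-1$ and type $(1,0)$. Let $\Xi$ be the $Q_F$-self-adjoint part of $\nabla$, so that $|\nabla Q_F|=2|\Xi|$.

The degree $-1$ parts of $\Psi$ and $\Xi$ are $(\theta\pm\alpha_1^*)/2$. In degrees other than $\pm1$, their parts have equal norms. Hence
$$|\Psi|^2-|\Xi|^2=2\operatorname{Re}\langle\theta,\alpha_1^*\rangle.$$
By flatness, the curvature of $\nabla_0$ on $\bigotimes_p\det F^p$ is $\operatorname{tr}(\theta\wedge\alpha_1)$. This connection differs from the Chern connection by $O(|\Psi|)$. Put $d(F)=\sum_p\deg F^p$. For $V'$ and for each $\sigma$, equation (2) gives
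$$\int_{U(cL)}|\Psi|^2=4\pi d(F)+\int_{U(cL)}|\Xi|^2+O(1/L).\tag{3}$$

For $V'$, the term $\Xi$ is negligible. Let $F_j$ be the saturation of the filtration induced on the $j$-th simple quotient $\sigma_j$. Then
$$\sum_j|\Psi_{\sigma_j}|^2\le|\Psi_{V'}|^2,\qquad\sum_jd(F_j)\ge d(F').$$
Degrees lie in a fixed discrete group. So (3) forces equality in the second inequality, which means that no saturation was needed. It also gives $\int|\Xi_j|^2\lesssim1/L$.

Moreover, $\sup|\Xi_j|\to0$ after decreasing $c$. Indeed, suppose the derivative of $F_j$ were unbounded in normalized local flat frames. Brody rescaling would give a nonconstant transverse flag on $\mathbb C$ with $\Psi=\Xi=0$. This forces $\theta=0$, a contradiction. So $Q_{F_j}$ is locally $C^\infty$-bounded, and the integral bound gives the pointwise one.

*Step 5. Positivity.* Fix $(\sigma,F)=(\sigma_j,F_j)$. The polarization of $V$ makes $\bar\sigma^\vee$, with its dual metric, a subquotient of $V$. Choose $\ell\ll R\ll R'\ll L$, with $R$ dominating $\log L$ and the terms $o(L)$ in (1).

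By Corollary 7.2(3), there is a flat hermitian form $Q$ with $Q-Q_F\to0$ uniformly on $U(R')$. So $Q$ polarizes $F$ there.

On a leg, take a point of depth $R$ and rescale $z_a$ so that this point has imaginary part $1$. By Corollary 7.2(2), the rescaled monodromy logarithm is a constant matrix $N$ in a uniform basis. Let $(F_\infty,Q_\infty)$ be the limit of $(F_a,Q)$ in this basis.

For each fixed $\tau\ge1$, the metrics at depths $R$ and $\tau R$ are comparable. So by (1), $Q_\infty$ polarizes $e^{i\tau N}F_\infty$. By Lemma 2.1, $Q$ polarizes the nilpotent orbit of $F_a$ uniformly for all $y\ge R$. Its Hodge metric has polynomial distortion, so the error in (1) tends uniformly to zero in that metric. Thus $Q$ polarizes $F$ on all of $U$. ∎

## 9. Algebraicity and the end of the induction

**Proposition 9.1.** *For each $r$ there are finitely many Hodge families, quasi-finite over $M_{0,n}$, whose fibres include all integral Hodge local systems of rank $r$ on all $n$-punctured spheres.*

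*Proof.* The pairs $(Z,\chi)$, with $\chi$ an integral character of rank $r$, form a covering space of $M_{0,n}$. Let $\mathcal N$ be the subset of Hodge pairs. By shifting simple factors, we may keep all Hodge indices in $[0,r]$.

Proposition 7.1 applies to every sequence in $\mathcal N$, with any $L\gg\ell$. It places the sequence in a relatively compact part of a chart $X$. Countably many such parts suffice for all sequences. Finitely many therefore cover $\mathcal N$: otherwise, choose a sequence whose $i$-th term avoids the first $i$ of them.

We claim that the Hodge locus in $X^\circ$ is closed and has analytic closure in $X$. It suffices to treat one simple factor $\sigma$. By (R1) and simplicity, its normalized Hodge metrics are precompact locally on $X^\circ$. So the locus is closed. By (R1), the Hodge subbundles also have bounded degrees.

Consider the transverse flags of subbundles of the canonical extensions with these degrees. By [D70] and the relative Quot construction, they form a Zariski open subset of a space projective over $X$. The polarized flags are closed in this subset by precompactness. They are open in it by continuity away from the punctures, and by Lemma 2.1 and approximation by nilpotent orbits near the punctures. So they form a union of connected components. Remmert's theorem proves the claim.

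Thus $\mathcal N$ is analytic. It is finite over $M_{0,n}$, by closedness and the case of bounded $\ell$ in 7.1(1). Over any algebraic subvariety of $M_{0,n}$, the finite cover by charts shows that $\mathcal N$ has finitely many irreducible components. Their images are closed analytic in $M_{0,n}$ and subanalytic in $\overline M_{0,n}$. Hence they are algebraic, by the definable Chow theorem [PS].

Locally, $\mathcal N$ embeds in $M_{0,n}$. So the normalization of a component is a finite unramified cover over the smooth locus of its image. Apply (R6) to this cover, and treat the remainder by Noetherian induction. ∎

*Proof of $H(n)$.* Move $Z$ as in Proposition 8.1. The semisimplification of $V$ is integral and Hodge, so it is $\mathbb V_b$ for one of the families in Proposition 9.1. The coordinates of $b$ are algebraic over $\kappa$, hence lie in $\kappa'$. Replace $B$ by the smooth locus of the Zariski closure of this $\kappa'$-point. Then $b$ is generic and (a) holds.

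Apply Lemma 4.2 to $(V',F')$ and let the two points tend to punctures. This gives (b) exactly for the nilpotent orbits of $V'$. Proposition 8.1 transfers it to $V$ with negligible error.

For (c), apply Corollary 7.2(1) to $E$ and to $\mathbb V_b$. ∎

The induction is complete, so Proposition 9.1 holds for every $n$.

## 10. Proofs of the main results

*Proof of Theorem 1.* We may assume that the fibres have positive dimension. By Noetherian induction, we may replace $S$ by a nonempty smooth variety étale over it. So we may assume that the family has a section, a relative normal crossings compactification, and a general relative complete intersection curve.

After removing points, we may also assume that this curve $\mathcal C$ has a finite étale map $g$ to a family of punctured spheres, classified by a morphism $S\to M_{0,n}$. By the Lefschetz theorem, $\pi_1(C_s)\to\pi_1(Y_s)$ is onto.

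Let $V$ be integral and Hodge on $Y_s$. Then $g_*(V|_{C_s})$ is integral and Hodge of rank $r\deg g$. It is therefore a fibre of one of finitely many Hodge families $(B,\mathbb V)$. Moreover, $V|_{C_s}$ is a direct summand of $g^*g_*(V|_{C_s})$.

Over $S\times_{M_{0,n}}B$, consider the isomorphism classes of rank $r$ fibrewise summands of $g^*\mathbb V$ that are integral and come from $Y_s$. They form a finite covering space, which is algebraic. Each such summand is Hodge on $C_s$. Its variation extends across the removed points, where the monodromy is trivial. By (R6), it is Hodge on $Y_s$.

Stratify the covering space into smooth varieties and apply (R6) to each. This gives $T$ and the required variation. ∎

*Proof of Corollary 2.* Each connected component of $T$ contributes one orbit of characters. By the Jordan–Zassenhaus theorem, a semisimple rational representation has only finitely many isomorphism classes of lattices. ∎

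*Proof of Corollary 3.* The variation on $\mathcal Y\times_ST$ is integral, so it has quasi-unipotent local monodromy. Its connection and Hodge filtration are therefore algebraic [D70, Sch]. They define an algebraic morphism
$$T\to M_{dR}\times_SM_{Dol}$$
whose image is $NL$. Thus $NL$ and its images in both factors are constructible. They are closed analytic by [Si, Theorem 12.1], hence Zariski closed. The two inclusions are restrictions of the projections, so they are algebraic. ∎
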